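\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\delta}
\newcommand{\poly}{\operatorname{poly}}

\title{Linear-Size Distance Approximating Minors by Path Buying}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1+\eps)$-distance-approximating minor (DAM) of an edge-weighted graph is a minor that retains $k$ given terminals and preserves their distances up to a factor of $1+\eps$. Chang and Conroy [2025] proved that every $n$-vertex minor-free graph with weights in $[1,\Phi]$ has one of size $k\cdot\poly(\log n,\log\Phi,\eps^{-1})$. Their proof reroutes shortest paths along a hierarchy of separators at every distance scale.

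We give a short proof, which also improves the size to $O(k/\eps^6)$. In any graph, a greedy path-buying rule approximates $p$ given distances by a subgraph with $O(p^{3/2}/\eps)$ branching vertices. In minor-free graphs this yields a DAM of subquadratic size, and a recursion on ordinary vertex separators brings the size down to linear.
\end{abstract}

\section{Introduction}

Deleting and contracting edges is a natural way to compress a graph, because the result stays in every minor-closed family that contains the input. We want to do this while retaining the distances among a set $T$ of $k$ \emph{terminals}. An \emph{$\alpha$-distance-approximating minor} ($\alpha$-DAM) of an undirected edge-weighted graph $G$ is an edge-weighted minor $H$ of $G$ that contains $T$ and satisfies
\[
\dist_G(s,t)\le \dist_H(s,t)\le \alpha\cdot \dist_G(s,t)\qquad\text{for all } s,t\in T,
\]
where $\dist$ denotes shortest-path distance. We call $\alpha$ the \emph{stretch}. The \emph{size} of $H$ is its number of vertices. In a minor-free graph this also bounds the number of edges, up to a constant factor.

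Krauthgamer, Nguyen, and Zondiner~\cite{KNZ14} obtained exact DAMs of size $O(k^4)$ by overlaying all shortest paths between terminals. For planar graphs they proved lower bounds of $\Omega(k^2)$ at stretch $1$ and $\Omega(k/\eps)$ at stretch $1+\eps$. Cheung, Goranci, and Henzinger~\cite{CGH16} showed that in a planar graph it is enough to overlay $\tilde O(k/\eps)$ paths. Any two of these may cross, so their $(1+\eps)$-DAM has size $\tilde O(k^2/\eps^2)$. Chang, Krauthgamer, and Tan~\cite{CKT22} reached size $\tilde O(k/\eps^{O(1)})$ for planar graphs, with an emulator that is planar but need not be a minor.

Chang and Conroy~\cite{CC25} then proved that $n$-vertex minor-free graphs with weights in $[1,\Phi]$ have $(1+\eps)$-DAMs of size $O(k\cdot\eps^{-7}\log^{30}n\,\log^{13}(n\Phi))$. To our knowledge theirs is the only known proof of a near-linear bound. It arranges for each path to have only polylogarithmically many crossings charged to it. To achieve this, it places portals at every scale, detours each path against every ancestor separator at every scale, and then repairs the detours with a second recursion. We show that much cruder control over the crossings is enough.

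\subsection{Main Results}

Throughout, $h$ is fixed and hidden constants may depend on it.

\begin{theorem}\label{thm:main}
Let $G$ be a $K_h$-minor-free graph with positive edge weights, let $T\subseteq V(G)$, and let $\eps\in(0,1)$. Then $G$ has a $(1+\eps)$-DAM for $T$ of size $O(|T|/\eps^6)$, and one can be computed in polynomial time.
\end{theorem}

This implies the main theorem of~\cite{CC25}, including its quantitative form (Theorems~1.1 and~3.1 there). It also removes the dependence on $\Phi$, which is left open in their Remark~1.2, and it is optimal in $|T|$.

The proof cites three classical facts. Two are also the starting point of~\cite{CC25}: shortest-path separators, which rest on the graph minor structure theorem, and $\eps$-covers. The third is the separator theorem of Alon, Seymour, and Thomas. We use no lemma from~\cite{CC25} or~\cite{CKT22}.

The speed-up argument of~\cite{CC25} applies to our construction too, so we also recover their running time.

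\begin{theorem}\label{thm:fast}
If $G$ has $n$ vertices and weights in $[1,\Phi]$, then a $(1+\eps)$-DAM of size $O(|T|\,\eps^{-6}\log^6 n)$ can be computed in time $n\cdot\poly(\log n,\log\Phi,\eps^{-1})$.
\end{theorem}

\subsection{Technical Overview}

\paragraph{Subquadratic size is enough.}
Suppose that for some constant $\gamma>0$ we can always find a DAM of size $O(k^{2-\gamma})$ and stretch $1+k^{-\gamma}$. This DAM is minor-free, so it has a balanced separator with $O(k^{1-\gamma/2})$ vertices. We make these vertices terminals and recurse on both sides, until only $\poly(1/\eps)$ terminals remain. Each split multiplies the stretch and the total number of terminals by $1+k^{-\Omega(1)}$. Since $k$ falls geometrically, both products converge, and the result has linear size.

\paragraph{Beating the quadratic bound.}
Standard tools reduce the task to approximating the distances of $p=\tilde O(k/\eps)$ pairs of vertices. It remains to do so with polynomially fewer than $p^2$ branching vertices. We process the pairs from shortest to longest, and cut every path we buy into $O(1/\eps)$ pieces, called clusters. By the choice of order, each existing cluster is tiny compared with the current path. We first buy a head and a tail of the current path, each meeting $y$ clusters. If that does not already give a good route, we buy the middle too. In that case every cluster in the middle becomes joined by a shortest path to $y$ clusters to which it was not so joined before. There are only $O(p^2/\eps^2)$ pairs of clusters, so the total cost is $O(py+p^2/(\eps^2y))$.

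\paragraph{Origins of the ideas.}
Path buying was introduced by Baswana, Kavitha, Mehlhorn, and Pettie~\cite{BKMP05} for additive spanners. Our count of cluster pairs is close to that of Cygan, Grandoni, and Kavitha~\cite{CGK13} for pairwise spanners, and buying the two ends of a path is a device used by Chechik~\cite{Che13}. Those works count edges in unweighted graphs and fix their clusters in advance. We count branching vertices and take the clusters from the shorter paths already bought, which is why no distance scales appear.

Our recursion follows the pattern of Frederickson's $r$-divisions~\cite{Fre87}. Allowing error $k^{-\Omega(1)}$ on a piece with $k$ terminals is an idea from~\cite{CKT22}. Both~\cite{CKT22} and~\cite{CC25} repeatedly compress the pieces of a separator decomposition. We use such compression to lower the exponent in the size bound.

\paragraph{Paper Outline.}
Section~\ref{S:prelim} collects the tools. Section~\ref{S:framework} derives Theorem~\ref{thm:main} from two lemmas, which are proved in Sections~\ref{S:buy} and~\ref{S:pairs}. Section~\ref{S:fast} proves Theorem~\ref{thm:fast}.

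\section{Preliminaries}\label{S:prelim}

Graphs are undirected, have positive edge weights, and may be disconnected. Among parallel edges we keep only a shortest one. Logarithms are to base~$2$.

\paragraph{Unique shortest paths.}
We break ties by adding an infinitesimal multiple of $2^{-i}$ to the weight of the $i$th edge. Shortest paths are then unique, so two shortest paths $\pi$ and $\sigma$ that meet do so in a single subpath. A path can leave that subpath only at its ends, which gives the following.

\begin{observation}\label{obs:split}
At most two vertices of $\pi\cap\sigma$ are incident to an edge of $\pi$ that is not on $\sigma$.
\end{observation}

\paragraph{Topological minors.}
All our minors $H$ of $G$ are \emph{topological}. That is, $V(H)\subseteq V(G)$, and each edge $uv$ of $H$ represents a $u$--$v$ path in $G$ of the same length, where these paths are internally disjoint from each other and from $V(H)$. From now on this is part of the definition of a DAM. The inequality $\dist_G\le\dist_H$ is then automatic, and an $\alpha$-DAM of a $\beta$-DAM is an $\alpha\beta$-DAM.

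\begin{observation}[Suppression]\label{obs:suppress}
Let $F$ be a subgraph of $G$ that contains $T$. Let $W$ consist of $T$ and the vertices whose degree in $F$ is not $2$. Then $G$ has a topological minor on vertex set $W$ with the same terminal distances as $F$.
\end{observation}
\begin{proof}
Turn each path of $F$ that joins two vertices of $W$, and has no internal vertex in $W$, into an edge.
\end{proof}

\begin{observation}[Gluing]\label{obs:glue}
Let $G$ be the union of edge-disjoint subgraphs $G_1,\dots,G_m$. Let $T_i$ be the set of vertices of $G_i$ that lie in $T$ or in another $G_j$. If each $H_i$ is an $\alpha$-DAM for $(G_i,T_i)$, then $\bigcup_i H_i$ is an $\alpha$-DAM for $(G,T)$.
\end{observation}
\begin{proof}
The paths that represent edges of $H_i$ have their internal vertices outside $T_i$, hence outside every other $G_j$. So the union is a topological minor of $G$. A shortest path between terminals breaks into subpaths, each lying in some $G_i$ with both ends in $T_i$, and $H_i$ approximates each such subpath within a factor of $\alpha$.
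\end{proof}

\paragraph{Separators and covers.}
The objects in the next three lemmas can all be computed in polynomial time.

\begin{lemma}[Alon, Seymour, and Thomas~\cite{AST90}]\label{lem:ast}
Let $G$ be an $n$-vertex $K_h$-minor-free graph and let $T\subseteq V(G)$. There are sets $A\cup B=V(G)$ with $|A\cap B|=O(\sqrt n)$ such that no edge joins $A\setminus B$ to $B\setminus A$, and each of $A\setminus B$ and $B\setminus A$ contains at most $\frac23|T|$ vertices of $T$.
\end{lemma}

\begin{lemma}[Abraham and Gavoille~\cite{AG06}]\label{lem:ag}
Every connected weighted $K_h$-minor-free graph $R$ has vertex sets $S_1,\dots,S_q$, with $q=O(1)$, such that each $S_i$ is the union of $O(1)$ shortest paths of $R_i:=R-(S_1\cup\dots\cup S_{i-1})$, and every component of $R-(S_1\cup\dots\cup S_q)$ has at most $|V(R)|/2$ vertices.
\end{lemma}

\begin{lemma}[Thorup~{\cite[Lemma 3.4]{Tho04}}]\label{lem:cover}
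Let $Q$ be a shortest path in a graph $R$, let $t$ be a vertex in the same component, and let $\eta\in(0,1)$. There is a set of $O(1/\eta)$ vertices of $Q$, called an \emph{$\eta$-cover} of $t$ on $Q$, that contains for every $v\in Q$ a vertex $c$ with $\dist_R(t,c)+\dist_Q(c,v)\le(1+\eta)\,\dist_R(t,v)$.
\end{lemma}

\section{A framework for linear-size distance-approximating minors}\label{S:framework}

\subsection{Ingredients: Few pairs and few branching vertices}

The first ingredient is standard. It says that the terminal distances are captured by a near-linear number of vertex pairs.

\begin{lemma}[Pairs Lemma]\label{lem:pairs}
Let $G$ be an $n$-vertex $K_h$-minor-free graph with $k\ge2$ terminals, and let $\eta\in(0,1)$. In polynomial time one can find a set $\Pi$ of $O(k\log n/\eta)$ pairs of vertices with the following property. Any two terminals $s,t$ in the same component are joined by a sequence $s=v_0,v_1,\dots,v_m=t$ in which every $\{v_{j-1},v_j\}$ is in $\Pi$, and $\sum_j\dist_G(v_{j-1},v_j)\le(1+\eta)\,\dist_G(s,t)$.
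\end{lemma}

The second ingredient is the main step. It holds in every graph. Throughout, a pair consists of two distinct vertices in the same component.

\begin{lemma}[Path-Buying Lemma]\label{lem:buy}
Let $\Pi$ be a set of $p$ pairs of vertices in a graph $G$, and let $\eta\in(0,1)$. In polynomial time one can find a subgraph $F$ of $G$ such that
\begin{itemize}
\item \textnormal{[Stretch.]} $\dist_F(s,t)\le(1+8\eta)\,\dist_G(s,t)$ for every $\{s,t\}\in\Pi$;
\item \textnormal{[Few branches.]} only $O(p^{3/2}/\eta)$ vertices of $F$ have degree other than $2$.
\end{itemize}
\end{lemma}

Together they give a DAM of subquadratic size.

\begin{lemma}\label{lem:subquadratic}
For every $K_h$-minor-free graph with $k\ge2$ terminals and every $\eta\in(0,1)$, a $(1+\eta)$-DAM of size $O\big((k\log k)^{3/2}\,\eta^{-5/2}\big)$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
As in~\cite{KNZ14}, first overlay the shortest paths between all pairs of terminals. By Observations~\ref{obs:split} and~\ref{obs:suppress}, this gives an exact DAM of size $O(k^4)$. In this DAM, apply the Pairs Lemma and then the Path-Buying Lemma, both with parameter $\eta/10$. The number of pairs is $p=O(k\log k/\eta)$. The resulting subgraph has stretch at most $(1+\eta/10)(1+8\eta/10)\le1+\eta$ on the terminals. Add any missing terminals as isolated vertices, and apply Observation~\ref{obs:suppress}. This leaves $k+O(p^{3/2}/\eta)$ vertices.
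\end{proof}

\subsection{Constructing the minor}

We now prove Theorem~\ref{thm:main}. We may assume $|T|\ge2$. Set $K:=c/\eps^6$, where $c$ is a sufficiently large constant that depends only on $h$.

\begin{tcolorbox}
\textbf{Procedure} $\textsc{Shrink}(G,T)$. Let $k:=|T|$.
\begin{enumerate}
\item If $k\le K$, return the $(1+\eps/3)$-DAM given by Lemma~\ref{lem:subquadratic}.
\item Otherwise, let $G'$ be the $(1+k^{-1/6})$-DAM given by Lemma~\ref{lem:subquadratic}.
\item Apply Lemma~\ref{lem:ast} to $(G',T)$ to obtain $A$ and $B$, and let $S:=A\cap B$. Let $G_1:=G'[A]$, and let $G_2$ be $G'[B]$ without the edges inside $S$. Let $T_i:=(T\cap V(G_i))\cup S$.
\item Return $\textsc{Shrink}(G_1,T_1)\cup\textsc{Shrink}(G_2,T_2)$.
\end{enumerate}
\end{tcolorbox}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every graph in the recursion is a minor of the input, and so is $K_h$-minor-free. Say that a call is a \emph{leaf} if it stops at Step~1, and a \emph{split} otherwise. In a split, $G'$ has $O(k^{23/12}\log^{3/2}k)$ vertices, so $|S|=O(k^{23/24}\log^{3/4}k)$. As $k>c$ and $c$ is large, we get $|S|\le k^{24/25}\le k/12$. Hence
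\begin{equation}\label{eq:split}
k/3\le|T_i|\le 3k/4
\qquad\text{and}\qquad
|T_1|+|T_2|\le(1+2k^{-1/25})\,k.
\end{equation}
In particular, the recursion terminates. Let $k_1,k_2,\dots$ be the numbers of terminals in the splits along any root-to-leaf branch. They all exceed $K$, and each is at most $3/4$ of the previous one. So for each fixed $\gamma>0$,
\begin{equation}\label{eq:geometric}
\sum_j k_j^{-\gamma}\le \frac{K^{-\gamma}}{1-(3/4)^\gamma}=O(K^{-\gamma}).
\end{equation}

\smallskip\noindent\textbf{Stretch.}
By Observation~\ref{obs:glue}, a split returns a DAM whose stretch is at most $1+k^{-1/6}$ times the larger stretch of its two recursive calls. Taking the worst branch and using~\eqref{eq:geometric}, the final stretch is at most
\[
\Big(1+\frac\eps3\Big)\prod_j\big(1+k_j^{-1/6}\big)
\le\exp\Big(\frac\eps3+O(c^{-1/6}\eps)\Big)\le e^{\eps/2}\le1+\eps.
\]

\smallskip\noindent\textbf{Size.}
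For a call, let $\rho$ be the total number of terminals in the leaves of its subtree, divided by its own number of terminals. A leaf has $\rho=1$. By~\eqref{eq:split}, a split has $\rho$ at most $1+2k^{-1/25}$ times the larger value of its two recursive calls. So~\eqref{eq:geometric} gives $\rho\le\exp(O(K^{-1/25}))\le2$ at the root. Thus the leaves have at most $2|T|$ terminals in total. A leaf with $k\le K$ terminals returns a graph of size
\[
O\big((k\log k)^{3/2}\eps^{-5/2}\big)
\le k\cdot O\big(K^{1/2}\log^{3/2}K\cdot\eps^{-5/2}\big)
= k\cdot O\big(\eps^{-11/2}\log^{3/2}(2/\eps)\big)=O(k/\eps^6).
\]
The output is the union of these graphs, so it has size $O(|T|/\eps^6)$.

\smallskip\noindent\textbf{Runtime.}
Every leaf has a terminal, so there are $O(|T|)$ calls. Each takes polynomial time.
\end{proof}

\section{Proof of Lemma~\ref{lem:buy}: Path buying}\label{S:buy}

Let $y:=\lceil\sqrt p/\eta\rceil$. We grow a subgraph $F$, initially empty, together with a partition of $V(F)$ into \emph{clusters}. A cluster never changes once it is created. There is one round for each pair in $\Pi$, and the pairs are taken in order of nondecreasing distance.

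\begin{tcolorbox}
\textbf{The round for $\{s,t\}$.} Let $\pi$ be the shortest $s$--$t$ path in $G$, and let $\ell$ be its length.
\begin{enumerate}
\item Divide the vertices of $\pi$ into three subpaths. The \emph{head} is the longest prefix that meets at most $y$ clusters. The \emph{tail} is the longest suffix of the rest that meets at most $y$ clusters. The \emph{middle} is what remains. The tail and the middle may be empty.
\item If adding the head and the tail to $F$ makes $\dist_F(s,t)\le(1+8\eta)\ell$, add these two paths. Otherwise add all of $\pi$, and call the round \emph{full}.
\item Cut each added path into at most $2/\eta$ subpaths of length at most $\eta\ell$, by grouping its vertices $v$ according to $\lfloor\dist_G(s,v)/(\eta\ell)\rfloor$. In each such subpath, the vertices that are new to $F$, if there are any, form a new cluster. The subpath is the \emph{spine} of that cluster.
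\end{enumerate}
\end{tcolorbox}

Step~2 guarantees the [stretch] property, so it remains to prove [few branches]. The total number of clusters is $N\le4p/\eta$. When we discuss a round, ``cluster'' means a cluster that exists at its start. Each such cluster lies on its spine, which is a shortest path of $G$ contained in $F$. Because of the order of the rounds, this spine has length at most $\eta\ell$ for the \emph{current} value of $\ell$.

For a full round, let $x$ be the number of clusters that meet the middle. For any other round, let $x:=0$.

\begin{claim}\label{clm:middle}
The sum of $x$ over all rounds is at most $N^2/y$.
\end{claim}
\begin{proof}
Call two clusters $A$ and $B$, possibly equal, \emph{linked} if $F$ contains a shortest path of $G$ that meets both. Linked clusters stay linked. If $A$ and $B$ are linked at the start of a round, then
\begin{equation}\label{eq:link}
\dist_F(a,b)\le\dist_G(a,b)+4\eta\ell\qquad\text{for all }a\in A,\ b\in B.
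\end{equation}
Indeed, let the linking path meet $A$ at $a'$ and $B$ at $b'$. Walking along the two spines gives $\dist_F(a,b)\le\dist_G(a',b')+2\eta\ell$, and the triangle inequality gives $\dist_G(a',b')\le\dist_G(a,b)+2\eta\ell$.

Consider a full round with $x>0$. The middle is nonempty and each vertex is in at most one cluster. So by maximality, the head and the tail each meet exactly $y$ clusters. Let $M$ be a cluster that contains a vertex $m$ of the middle. Suppose that, at the start of the round, $M$ is linked both to a cluster containing a vertex $a$ of the head and to a cluster containing a vertex $b$ of the tail. The vertices $s,a,m,b,t$ occur in this order on $\pi$. By~\eqref{eq:link}, adding the head and the tail would give
\[
\dist_F(s,t)\le\dist_G(s,a)+\big(\dist_G(a,m)+4\eta\ell\big)+\big(\dist_G(m,b)+4\eta\ell\big)+\dist_G(b,t)=(1+8\eta)\ell,
\]
and the round would not be full.

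Hence $M$ is linked to none of the $y$ clusters of the head, or to none of the $y$ clusters of the tail. Once $\pi$ is added, $M$ is linked to all of them. So at least $xy$ ordered pairs of clusters become linked in this round. There are only $N^2$ ordered pairs in all.
\end{proof}

We can now count the vertices of the final graph $F$ whose degree is not $2$. A vertex of degree at most $1$ is an end of an added path, so there are at most $4p$ of these.

Charge a vertex $v$ of degree at least $3$ to the last round in which it gains an edge. All edges added in that round lie on $\pi$, so $v$ gains at most two. Hence $v$ was already in $F$, in some cluster $C$. A new edge at $v$ lies on $\pi$ but not on the spine of $C$. By Observation~\ref{obs:split}, at most two vertices of $C$ are charged to this round. The paths added in the round meet at most $2y+x$ clusters, so the round is charged at most $4y+2x$ times.

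By Claim~\ref{clm:middle}, the number of vertices of degree other than $2$ is at most
\[
4p+4py+2N^2/y=O(p^{3/2}/\eta).
\]
This proves Lemma~\ref{lem:buy}.\qed

\section{Proof of Lemma~\ref{lem:pairs}: Pairs from path separators}\label{S:pairs}

This is the portal construction of~\cite{Tho04,AG06}, used in the same way as in~\cite{CGH16}.

Run the following procedure on each component $R$ of $G$. Take $S_i$ and $R_i$ from Lemma~\ref{lem:ag}. Consider each $i$ and each path $Q$ making up $S_i$. For every terminal $t$ in the same component of $R_i$ as $Q$, choose an $\eta$-cover $C(t,Q)$ of $t$ on $Q$ in the graph $R_i$. Add to $\Pi$
\begin{itemize}
\item the pair $\{t,c\}$, for every such $t$ and every $c\in C(t,Q)\setminus\{t\}$;
\item every pair of vertices of $\bigcup_t C(t,Q)$ that are consecutive along $Q$.
\end{itemize}
Then recurse on the components of $R-(S_1\cup\dots\cup S_q)$.

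\smallskip\noindent\textbf{Size.}
A terminal lies in $O(\log n)$ of the graphs $R$, and in each it accounts for $O(1/\eta)$ pairs. So $|\Pi|=O(k\log n/\eta)$.

\smallskip\noindent\textbf{Stretch.}
Let $\pi$ be the shortest path in $G$ between terminals $s$ and $t$, and let $R$ be the deepest graph of the recursion that contains $\pi$. Then $\pi$ meets some $S_i$. For the least such $i$, the path $\pi$ lies in $R_i$ and meets a path $Q$ of $S_i$ at some vertex $v$. Let $c\in C(s,Q)$ and $c'\in C(t,Q)$ be the vertices that Lemma~\ref{lem:cover} provides for $v$. Go from $s$ to $c$, then through consecutive cover vertices along $Q$ to $c'$, and then to $t$. Every step between distinct vertices is a pair in $\Pi$. The $G$-distances of these steps sum to at most
\[
\dist_{R_i}(s,c)+\dist_Q(c,v)+\dist_Q(v,c')+\dist_{R_i}(c',t)
\le(1+\eta)\big(\dist_{R_i}(s,v)+\dist_{R_i}(v,t)\big)=(1+\eta)\,\dist_G(s,t).
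\]
This proves Lemma~\ref{lem:pairs}, and completes the proof of Theorem~\ref{thm:main}.\qed

\section{Fast construction}\label{S:fast}

This section is needed only for Theorem~\ref{thm:fast}. The argument is the one in~\cite[Section~7]{CC25}, which builds on~\cite{CKT22}.

We use a result of Holm and Rotenberg~\cite[Appendix~A]{HR24}. Given an $m$-vertex $K_h$-minor-free graph and $r\le m$ with $r=\Omega(\log m)$, one can partition the edges in linear time into $O(m/r)$ regions. Each region has at most $r$ vertices, of which $O(r^{2/3}\log^{1/3}m)$ are \emph{boundary vertices}, meaning that they lie in another region too.

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $\eta:=\eps/(2\log n+2)$. Choose $\kappa=\Theta(\eta^{-6})$, with $\kappa\ge\log n$, so that Theorem~\ref{thm:main} gives $(1+\eta)$-DAMs with at most $\kappa$ vertices per terminal. Let $r:=\lceil c'\kappa\rceil^4$ for a large constant $c'$.

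Repeat the following while the current graph has $m>4\kappa|T|$ vertices. If $m\le r$, apply Theorem~\ref{thm:main} to the whole graph and stop. Otherwise divide the graph into regions, discarding isolated non-terminals and keeping isolated terminals as they are. Counted with multiplicity, the number of boundary vertices is $O(mr^{-1/3}\log^{1/3}n)\le m/(4\kappa)$. Replace each region by a $(1+\eta)$-DAM for its terminals and boundary vertices. By Observation~\ref{obs:glue}, the result is a $(1+\eta)$-DAM of the current graph. Its size is at most $\kappa|T|+m/4\le m/2$.

There are at most $\log n+1$ iterations, so the stretch is at most $e^{\eps/2}\le1+\eps$. Each iteration takes time $m\cdot\poly(r,\log\Phi)$. The final size is at most $4\kappa|T|=O(|T|\,\eps^{-6}\log^6n)$.
\end{proof}

\end{document}
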